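\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{palatino,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\nul}{\mathcal{N}}
\newcommand{\pla}{\mathcal{P}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\Noisy}{\mathsf{Noisy}}
\newcommand{\Unif}{\mathsf{Unif}}

\title{On deriving the Planted Clique Hypothesis\\ from polynomials modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The \emph{Planted Clique Hypothesis} says that no efficient algorithm detects a
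clique of size $n^{1/2-\Omega(1)}$ planted in $G(n,1/2)$. Many reductions start
from this hypothesis. We give one that ends there.

We make two assumptions about random polynomials of constant degree in
$m=\Theta(\log n/\log\log n)$ variables, with coefficients modulo one. The first
is a structured form of Learning with Errors: noisy values of such a polynomial
at a sparse random set of small integer points look uniform. The second is that
one cannot tell from its noisy coefficients whether a polynomial vanishes on a
hidden subspace of dimension $(1/2-\Omega(1))m$. From these we deduce:
\begin{itemize}
\item \textbf{Hardness up to the square-root threshold.} The Planted Clique
Hypothesis holds for $k=n^{1/2-\alpha}$ and every $\alpha>0$.
\item \textbf{Hardness of the variants.} The same holds at every constant edge
density, for hypergraphs of every constant arity, and for bicliques with any
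polynomial imbalance between the sides.
\end{itemize}
The two assumptions are new in this form, and we do not derive them from standard
ones. We support them with unconditional lower bounds against restricted tests,
and we show that the constant $1/2$ in the second cannot be increased.
\end{abstract}

\section{Introduction}

In the Planted Clique problem, an algorithm sees a graph and must decide which of
two models produced it. The null model is the random graph $G(n,1/2)$. The planted
model $G(n,1/2,k)$ starts from the null model, marks each vertex independently with
probability $k/n$, and joins all pairs of marked vertices. The \emph{advantage} of
a test is the absolute difference between its acceptance probabilities under the
two models.

Exhaustive search solves the problem when $k$ is a large multiple of $\log n$.
Polynomial-time algorithms are known only for $k=\Omega(\sqrt n)$ \cite{AKS98},
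and the exponent $1/2$ is believed to be optimal.

\begin{conjecture}[Planted Clique Hypothesis]\label{conj:pc}
For every $0<\alpha<1/2$, every randomized polynomial-time test has advantage
$o(1)$ in distinguishing $G(n,1/2,n^{1/2-\alpha})$ from $G(n,1/2)$.
\end{conjecture}

Much is known about what follows from this conjecture. Hirahara and Shimizu
\cite{HS24} proved that many of its formulations are equivalent. Nagda and
Raghavendra \cite{NR25} proved that it determines the best efficient advantage up
to a factor $1+o(1)$. These arguments shrink the clique, so they must begin with
hardness close to $\sqrt n$.

The evidence for that starting point consists of lower bounds in restricted
models, such as \cite{Jer92,FGRVX17,BHKKMP19}. The low-degree conjecture would have
turned such bounds into general ones, but it has counterexamples
\cite{BHJK25,Mao26}. This leads us to ask:
\begin{quote}
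\centering\emph{Can hardness of Planted Clique near $\sqrt n$ be derived, by a
reduction, from problems that are not about planted subgraphs?}
\end{quote}
We give such a derivation from two problems about polynomials.

\paragraph{Polynomials modulo one.}
Let $\T=\mathbb{R}/\Z$. A polynomial with coefficients in $\T$ takes a well-defined
value in $\T$ at each integer point. A \emph{$B$-box} is a set
$\prod_{i=1}^m\{0,\dots,L_i-1\}\subset\Z^m$ with $B\le L_i\le mB$ for all $i$.

Given a box $\Omega$, let $u_1,\dots,u_n$ be a uniformly random list of distinct
points of $\Omega$. Let $P$ be a polynomial of degree at most $d$ with independent
uniform coefficients in $\T$, and let $e_1,\dots,e_n$ be independent
$N(0,\eta^2)$ variables. We write $\Noisy(\Omega,n,d,\eta)$ for the law of
\[
\big(u_i,\;P(u_i)+e_i \bmod 1\big)_{i\le n}.
\]
We write $\Unif(\Omega,n)$ for the law in which the second components are instead
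independent and uniform.

\begin{hypothesis}[Noisy Polynomial Hypothesis]\label{hyp:np}
For every $0<\gamma<1$ and $C\ge1$ there is a degree $d\ge1$ such that the
following holds for every constant $c\ge1$ and all large $m$. If $\Omega\subset\Z^m$
is a $B$-box with $m\le B\le m^c$, and $n\le|\Omega|^{1-\gamma}$, then circuits of
size $m^{cm}$ distinguish $\Noisy(\Omega,n,d,m^{-c})$ from $\Unif(\Omega,n)$ with
advantage at most $|\Omega|^{-C}$.
\end{hypothesis}

This is Learning with Errors \cite{Reg09} in which each sample vector lists the
monomials of a small random point. The secret has $\Theta(m^d)$ coordinates, and
we ask only for security $2^{O(m\log m)}$. The points must be sparse in the box,
since finite differences would otherwise cancel $P$. The hypothesis involves no
planted subset and no square-root threshold.

\paragraph{Hidden subspaces.}
Fix constants $s,D\ge2$. Consider polynomials $Y(u_1,\dots,u_s)$ with coefficients
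in $\T$, where each argument lies in $\Z^m$ and $Y$ has degree at most $D$ in each
argument. A matrix $S\in\{0,1\}^{(m-r)\times(r+1)}$ defines an $r$-dimensional
affine subspace
\[
W_S=\{w_S(a):a\in\Z^r\},\qquad w_S(a)=\big(a,\;S\cdot(1,a)\big)\in\Z^m .
\]
\begin{itemize}
\item Under $\nul$, the coefficients of $Y$ are independent and uniform.
\item Under $\pla_S$, we draw $Y$ uniformly subject to
$Y(w_S(a_1),\dots,w_S(a_s))$ being the zero polynomial in $a_1,\dots,a_s$. We then
add independent $N(0,\eta^2)$ noise to every coefficient.
\end{itemize}
Let $\pla$ be the mixture of the $\pla_S$ over uniform $S$.

\begin{hypothesis}[Hidden Subspace Hypothesis]\label{hyp:hs}
For all constants $0<\beta<1/2$, $s,D\ge2$ and $c\ge1$, with
$r=\lfloor\beta m\rfloor$ and $\eta=m^{-c}$, circuits of size $m^{cm}$ distinguish
$\pla$ from $\nul$ with advantage $o(1)$.
\end{hypothesis}

The \emph{search form} of the hypothesis says instead that such circuits find $S$
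with probability $o(1)$. Either way, an instance is a noisy system of $\poly(m)$
constant-degree equations in $O(m^2)$ Boolean unknowns. The best attack we know
guesses columns of $S$ until the guess can be checked. It takes time
$\exp(m^{1+1/(sD-1)-o(1)})$.

\paragraph{Hardness of Planted Clique.}
Our main result is the following.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:np}, and let $0<\alpha<1/2$.
\begin{enumerate}
\item If Hypothesis~\ref{hyp:hs} holds for $s=2$, then polynomial-size circuits
distinguish $G(n,1/2,n^{1/2-\alpha})$ from $G(n,1/2)$ with advantage $o(1)$. In
particular, Conjecture~\ref{conj:pc} holds.
\item If its search form holds for $s=2$, then polynomial-size circuits recover
the planted set of $G(n,1/2,n^{1/2-\alpha})$ with probability $o(1)$.
\end{enumerate}
\end{theorem}

The reduction expands an instance of size $(\log n)^{O(1)}$ into an $n$-vertex
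graph. A subspace of dimension $\beta m$ becomes a clique of size nearly
$n^\beta$. Together with \cite{NR25}, this identifies the best efficient test.

\begin{corollary}\label{cor:opt}
Under Hypotheses~\ref{hyp:np} and~\ref{hyp:hs}, for $k=n^{1/2-\alpha}$, every
randomized polynomial-time test for Planted Clique has advantage at most
$(1+o(1))\,k^2/(2\sqrt\pi\,n)$. Counting edges attains this bound.
\end{corollary}

\paragraph{Other densities, bicliques and hypergraphs.}
Reductions in statistics often assume variants of Conjecture~\ref{conj:pc} as
separate hypotheses \cite{BB20,LZ20}. Let $H_s(n,p,k)$ be the random $s$-uniform
hypergraph of density $p$, in which each vertex is marked with probability $k/n$
and all edges on marked vertices are added. Its $s$-partite version
$H_s(\vec n,p,\vec k)$ has parts of sizes $n_1,\dots,n_s$, and marks vertices of
part $\ell$ with probability $k_\ell/n_\ell$. For $s=2$ this is the planted
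biclique model.

\begin{theorem}\label{thm:variants}
Fix $s\ge2$, $0<p<1$ and $0<\alpha<1/2$. Assume Hypothesis~\ref{hyp:np}, and
Hypothesis~\ref{hyp:hs} for this $s$. Then polynomial-size circuits have advantage
$o(1)$ in distinguishing
\begin{enumerate}
\item $H_s(n,p,k)$ from $H_s(n,p,0)$, whenever $k\le n^{1/2-\alpha}$;
\item $H_s(\vec n,p,\vec k)$ from $H_s(\vec n,p,\vec 0)$, whenever
$n_1,\dots,n_s$ are polynomially related and $k_\ell\le n_\ell^{1/2-\alpha}$ for
every $\ell$.
\end{enumerate}
\end{theorem}

\paragraph{Evidence for the hypotheses.}
We also prove three unconditional statements.

\begin{theorem}[Informal version of Propositions~\ref{prop:indep}--\ref{prop:easy}]
For large constant $d$ and all but a tiny fraction of point lists, the values in
Hypothesis~\ref{hyp:np} are exactly $\lfloor m/2\rfloor$-wise independent. For
$\beta<1/2$, the hidden subspace problem fools linear combinations of tests that
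each inspect a subspace of dimension $m^{1/(sD)}$. For $\beta>1/2$, $s=2$ and
small noise, it can be solved in time $m^{O(m)}$.
\end{theorem}

\paragraph{What is not proved.}
One would like to derive Conjecture~\ref{conj:pc} from a standard assumption, such
as ordinary Learning with Errors or worst-case lattice hardness. We fall short of
that. Our hypotheses have not received comparable scrutiny, and lower bounds against
restricted tests do not prove them. Moreover, the reduction inherits the exponent
$1/2$ from the hidden subspace problem, which is an algebraic analogue of Planted
Clique.

\subsection{Related Work}

\paragraph{Planted Clique.}
The problem goes back to Jerrum \cite{Jer92} and Ku\v{c}era \cite{Kuc95}. The
reductions to it that we know of, for cliques of polynomial size, start from other
clique problems in graphs or hypergraphs. Examples are the equivalences of
\cite{HS24}, which include a worst-case problem on incompressible graphs, and the
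amplification theorem of \cite{NR25}. We borrow from those papers the vertex
resampling step that adjusts the clique size.

\paragraph{Hidden subspaces.}
Hiding a subspace in the zero set of random polynomials is the idea behind
oil-and-vinegar signatures \cite{KPG99} and the quantum money proposal of Aaronson
and Christiano \cite{AC12}. The special role of half the dimension appears in the
Kipnis--Shamir attack \cite{KS98}. The work closest in spirit to
Hypothesis~\ref{hyp:hs} is that of Liu, Qiao, Tang and Zhang \cite{LQTZ26}, who
introduce a tensor analogue of Planted Clique over finite fields and study its
algorithms and cryptographic uses. The analogy between cliques and subspaces is
therefore not ours. Our contribution is a reduction from a problem of this kind to
Planted Clique itself.

\paragraph{Noisy polynomials.}
Noisy interpolation was proposed as a source of hardness by Naor and Pinkas
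\cite{NP99}. Garcia-Morchon, Rietman, Shparlinski and Tolhuizen \cite{GRST14} study
the univariate problem with small additive errors and points from a short interval.
The type of noise matters. When only some values are corrupted, Reed--Muller
decoding can succeed even if the values have high independence \cite{BLRS26}.
Those decoders use the positions that have no error, whereas in
Hypothesis~\ref{hyp:np} every value is perturbed. Our method of expanding one
argument at a time follows the synthesizers of Naor and Reingold \cite{NR99} and
their lattice versions \cite{BPR12}.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:overview} outlines
the reduction for graphs. Section~\ref{sec:reduction} proves a general reduction
theorem. Section~\ref{sec:evidence} proves the unconditional bounds.
Section~\ref{sec:main} chooses parameters and proves the main theorems.

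\section{Preliminaries}\label{sec:prelim}

\paragraph{Indistinguishability.}
Two distributions are \emph{$(t,\delta)$-indistinguishable} if no randomized
circuit of size $t$ has advantage above $\delta$. As is customary for Learning with
Errors, we describe circuits as handling real numbers and sampling exactly. In our
applications all arrays have $m^{O(m)}$ entries, and all noise widths and
multipliers are polynomial in $m$ or $1/m$. Working with $m^3$ bits of precision
then changes each probability by at most $2^{-m^2}$, which we ignore.

\paragraph{Monomials.}
Let $R=\binom{m+D}{D}$, and let $\phi(u)\in\Z^R$ list the monomials of degree at
most $D$ in $u$. We identify $Y$ with its array of coefficients, indexed by
$[R]^s$, so that
\[
Y(u_1,\dots,u_s)=\langle Y,\;\phi(u_1)\otimes\dots\otimes\phi(u_s)\rangle .
\]

\paragraph{Coordinates adapted to the subspace.}
Fix $S$ with $1\le r\le m-2$. For $u=(a,x)\in\Z^r\times\Z^{m-r}$, put
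$z(u)=x-S\cdot(1,a)$. Then $W_S=\{u:z(u)=0\}$. Define
\[
\psi(u)=\phi\big(a,z(u)\big)=M\phi(u).
\]
The substitution $(a,x)\mapsto(a,z)$ and its inverse are affine with integer
coefficients, so $M\in GL_R(\Z)$. Each row of $M$ has $\ell_1$ norm at most
$(r+2)^D$. Hence
\begin{equation}\label{eq:M}
\|M\|_{\mathrm{op}}\le\sqrt R\,m^D .
\end{equation}
Let $I\subset[R]$ index the coordinates of $\psi$ that involve no $z$ variable.
The coefficients of $Y$ in the basis $\psi$ are $X=(M^{-\top})^{\otimes s}Y$. This
change of basis is an automorphism of the torus, so it preserves the uniform
distribution. Restricting to $W_S$ means setting $z=0$. Thus under $\pla_S$, before
noise is added, $X$ is zero on $I^s$ and is independent and uniform elsewhere.

\paragraph{Boxes.}
We use the $B$-box
\[
\Omega(r,B)=\{0,\dots,B-1\}^r\times\{0,\dots,mB-1\}^{m-r}.
\]
It contains $w_S(a)$ for every $a\in\{0,\dots,B-1\}^r$. So for every $S$,
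\begin{equation}\label{eq:box}
\frac{|W_S\cap\Omega(r,B)|}{|\Omega(r,B)|}=(mB)^{-(m-r)},
\qquad\text{and}\qquad |z_j(u)|\le mB\ \text{ on }\Omega(r,B).
\end{equation}

\paragraph{Two classical facts.}

\begin{lemma}[Diaconis and Freedman \cite{DF80}]\label{lem:urn}
An urn holds $U$ balls of two colors. The sequences of colors in $n$ draws with and
without replacement have total variation distance at most $4n/U$.
\end{lemma}

\begin{lemma}[Rado--Horn theorem; see Edmonds \cite{Edm65}]\label{lem:cover}
A finite set of vectors is a union of $d$ linearly independent sets if every subset
$Z$ satisfies $|Z|\le d\cdot\mathrm{rank}(Z)$.
\end{lemma}

\section{Technical Overview for Planted Clique}\label{sec:overview}

Take $s=2$. We label the vertices by distinct random points $u_1,\dots,u_n$ of
$\Omega=\Omega(r,B)$. The clique will consist of the vertices whose labels fall in
$W_S$. If $B$ is a large power of $m$ and $n$ is nearly $|\Omega|$, then
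\eqref{eq:box} shows that there are nearly $n^{r/m}$ of them.

A first attempt is to join $i$ and $j$ when $Y(u_i,u_j)$ is within $1/4$ of zero.
This creates the clique. However, a test for Planted Clique is guaranteed to work
only when the other edges are independent. We therefore need the other edges to
look independent \emph{even to someone who knows the clique}, and any noise we add
for this purpose must leave the clique intact.

\paragraph{Step 1: One argument at a time.}
For each vertex $j$, form the polynomial $Y(u_j,\cdot)$ and add fresh noise to its
coefficients. Then evaluate it at every $u_i$, add fresh noise again, and
threshold. Each coefficient of $Y(u_j,\cdot)$ is a polynomial in $u_j$. Under the
null, Hypothesis~\ref{hyp:np} thus lets us replace the $n$ noisy polynomials by
independent uniform ones. A second application replaces their noisy values by
uniform ones. The labels are small integers, so evaluation magnifies the noise by
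only $\poly(m)$. Under $\pla_S$, every clique edge therefore survives.

\paragraph{Step 2: Polynomials that vanish on the subspace.}
Under $\pla_S$, some of the polynomials in Step 1 are conditioned to vanish on
$W_S$, and the hypothesis does not apply to them directly. Their law is unchanged
if we add $z_j\cdot P$, where $P$ is random and has degree one lower. From noisy
values of $P$ we can compute noisy values of $z_jP$, because $z_j(u)$ is a small
integer. This makes the values pseudorandom wherever $z_j\ne0$. Doing so for each
$j$ covers every point outside $W_S$.

\paragraph{Step 3: Noise in the unknown basis.}
Step 2 needs independent noise in the basis $\psi$, which the reduction does not
know. The reduction adds spherical Gaussian noise in the basis $\phi$. By
\eqref{eq:M}, this noise contains an independent summand that is spherical in the
basis $\psi$ and only polynomially narrower. Only the analysis uses this
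decomposition.

\section{Planted Cliques from Hidden Subspaces}\label{sec:reduction}

Fix constants $s\ge2$, $d\ge1$ and $0<p<1$, and put $D=d+1$. Let $1\le r\le m-2$.
For $\ell\in[s]$, let $\Omega_\ell=\Omega(r,B_\ell)$ and
$n_\ell\le|\Omega_\ell|/2$. Define
\[
N=\max(R,n_1,\dots,n_s),\qquad
F=\sqrt R\,\big(m\max_\ell B_\ell\big)^D,\qquad
\sigma=\frac{1}{mF^{s}},\qquad \tau=\frac{\sigma}{F^{s}} .
\]
Then $\|\phi(u)\|_2\le F$ on all the boxes, and $\|M\|_{\mathrm{op}}\le F$.

\paragraph{The reduction.} The input is an array $Y=Y^{(0)}$ indexed by $[R]^s$.
\begin{enumerate}
\item For each $\ell$, draw a uniform list $u^\ell_1,\dots,u^\ell_{n_\ell}$ of
distinct points of $\Omega_\ell$. In the \emph{partite mode} the $s$ lists are
independent. In the \emph{symmetric mode} all the $(B_\ell,n_\ell)$ are equal, and
one list is used $s$ times. Write $\mathbf u$ for the lists.
\item For $\ell=1,\dots,s$, compute
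\begin{align*}
&Y^{(\ell)}[i_1,\dots,i_\ell;\mu_{\ell+1},\dots,\mu_s]\\
&\qquad=\sum_{\mu\in[R]}\phi_\mu(u^\ell_{i_\ell})\,
Y^{(\ell-1)}[i_1,\dots,i_{\ell-1};\mu,\mu_{\ell+1},\dots,\mu_s]
+N(0,\sigma^2)\pmod 1,
\end{align*}
with fresh noise in every entry.
\item Output the set $H$ of tuples $(i_1,\dots,i_s)$ for which
$Y^{(s)}[i_1,\dots,i_s]$ is within $p/2$ of $0$ in $\T$.
\end{enumerate}
The reduction runs in time $\poly(N,\log F)$ and does not use $S$.

Let $H^*$ contain each tuple independently with probability $p$. Let $H^*_S$ be
$H^*$ together with all tuples whose $s$ labels lie in $W_S$.

\begin{theorem}\label{thm:general}
There is a bound $t_0=\poly(N,\log F)$ for which the following holds in both modes.
Assume:
\begin{enumerate}
\item $\eta\le\tau/F$. \hfill (small noise)
\item For each $\ell$, the distributions $\Noisy(\Omega_\ell,n_\ell,d,\eta)$ and
$\Unif(\Omega_\ell,n_\ell)$ are\\ $(t+t_0,\delta)$-indistinguishable.
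\hfill (pseudorandomness)
\end{enumerate}
Put
\[
\delta'=smN^{s-1}\delta+2N^s\exp\Big(-\frac{p^2m^2}{8(s+1)}\Big).
\]
If $Y\sim\nul$, then $(\mathbf u,H)$ and $(\mathbf u,H^*)$ are
$(t,\delta')$-indistinguishable. For every fixed $S$, if $Y\sim\pla_S$, then
$(\mathbf u,H)$ and $(\mathbf u,H^*_S)$ are $(t,\delta')$-indistinguishable.
\end{theorem}

A circuit in the last statement may have $S$ built in, so it can identify the
clique from the labels.

\subsection{Proof of Theorem~\ref{thm:general}}

We use the following lemma, which is proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lem:fiber}
Fix $S$, and let $\Omega=\Omega(r,B)$ with $mB\eta\le\tau$. Suppose that
$\Noisy(\Omega,n,d,\eta)$ and $\Unif(\Omega,n)$ are
$(t',\delta)$-indistinguishable. Let $u_1,\dots,u_n$ be a uniform list of distinct
points of $\Omega$. Let $g_i\sim N(0,\tau^2)$ and uniform $U_i\in\T$ be
independent. Then the following bounds hold for circuits of size
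$t'-\poly(n,R,\log B)$.
\begin{enumerate}
\item[(a)] If $f$ is a uniform polynomial of degree at most $D$, then
$(u_i,f(u_i)+g_i)_i$ and $(u_i,U_i+g_i)_i$ are distinguished with advantage at most
$\delta$.
\item[(b)] If $f$ is uniform subject to its $\psi$-coefficients on $I$ being zero,
then $(u_i,f(u_i)+g_i)_i$ and $(u_i,\mathbf 1[u_i\notin W_S]\,U_i+g_i)_i$ are
distinguished with advantage at most $(m-r)\delta$.
\end{enumerate}
\end{lemma}

We first treat $Y\sim\pla_S$.

\paragraph{Changing basis.}
Let $X^{(\ell)}$ be obtained from $Y^{(\ell)}$ by applying $M^{-\top}$ in each of
the last $s-\ell$ indices. Then $X^{(s)}=Y^{(s)}$, and
\begin{equation}\label{eq:rec}
X^{(\ell)}=\Ev_\ell\big(X^{(\ell-1)}\big)+G_\ell .
\end{equation}
Here $\Ev_\ell$ contracts index $\ell$ with the vectors $\psi(u^\ell_i)$. The array
$G_\ell$ is a fresh centered Gaussian with covariance
$\sigma^2\,\mathrm{Id}\otimes(M^{-\top}M^{-1})^{\otimes(s-\ell)}$. Its least
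eigenvalue is at least $\sigma^2F^{-2s}=\tau^2$. We may therefore write
\[
G_\ell=G'_\ell+G''_\ell ,
\]
where $G'_\ell$ has independent $N(0,\tau^2)$ entries and $G''_\ell$ is an
independent centered Gaussian.

\paragraph{The hybrids.}
Call an entry $[i_1,\dots,i_\ell;\mu_{\ell+1},\dots,\mu_s]$ \emph{inner} if the
labels $u^1_{i_1},\dots,u^\ell_{i_\ell}$ all lie in $W_S$ and the indices
$\mu_{\ell+1},\dots,\mu_s$ all lie in $I$. Let $A^{(\ell)}$ be an array that is zero
on inner entries and has fresh independent uniform values elsewhere.

Let $\xi^{(0)}$ be the real-valued noise in the definition of $\pla_S$, written in
the basis $\psi$. Define $\xi^{(\ell)}=\Ev_\ell(\xi^{(\ell-1)})+G_\ell$ over the
reals.

In hybrid $\ell$ we set $X^{(\ell)}=A^{(\ell)}+\xi^{(\ell)}\bmod 1$, continue with
\eqref{eq:rec} up to level $s$, and threshold. By Section~\ref{sec:prelim}, hybrid
$0$ is the real experiment.

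\paragraph{Neighboring hybrids.}
In hybrids $\ell-1$ and $\ell$, the array $X^{(\ell)}$ equals, respectively,
\begin{align*}
\big[\Ev_\ell(A^{(\ell-1)})+G'_\ell\big]&+\big[\Ev_\ell(\xi^{(\ell-1)})+G''_\ell\big],\\
\big[A^{(\ell)}+G'_\ell\big]&+\big[\Ev_\ell(\xi^{(\ell-1)})+G''_\ell\big].
\end{align*}
Given $\mathbf u$, the second bracket is independent of the first, and a circuit
that knows $S$ can sample it. So it suffices to compare the first brackets,
jointly with $\mathbf u$.

A \emph{fiber} is obtained by fixing every index except the $\ell$th. There are at
most $N^{s-1}$ fibers, and in either first bracket they are independent given
$\mathbf u$. Each fiber of $A^{(\ell-1)}$ is the vector of $\psi$-coefficients of a
polynomial $f$. There are two cases.
\begin{itemize}
\item Some fixed label is outside $W_S$, or some fixed monomial index is outside
$I$. Then $f$ is uniform, and so is the corresponding fiber of $A^{(\ell)}$. This
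is case (a) of Lemma~\ref{lem:fiber}.
\item Otherwise $f$ is zero on $I$ and uniform elsewhere. The fiber of
$A^{(\ell)}$ is zero at those $i$ with $u^\ell_i\in W_S$ and uniform elsewhere.
This is case (b).
\end{itemize}
The lemma applies because $mB_\ell\,\eta\le F\eta\le\tau$.

Replace the fibers one at a time. Given the list $u^\ell$ and one fiber, a circuit
can copy or sample the other lists, sample the other fibers, and finish the
experiment. Which case applies may depend on $\mathbf u$, but the circuit can
decide this. Splitting its acceptance event by case bounds the cost of one
replacement by $\delta+(m-r)\delta\le m\delta$. Hence hybrids $0$ and $s$ are
$(t,\,smN^{s-1}\delta)$-indistinguishable.

\paragraph{The last hybrid.}
In hybrid $s$, condition on $\mathbf u$ and $\xi^{(s)}$. The entries that are not
inner are independent and uniform, so they give independent edges with probability
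$p$. Each inner entry equals the corresponding entry of $\xi^{(s)}$.

Given $\mathbf u$, each entry of $\xi^{(s)}$ is a centered Gaussian. Computing in
the basis $\phi$, its variance is at most
\[
\eta^2F^{2s}+\sum_{\ell=1}^s\sigma^2F^{2(s-\ell)}\le\frac{s+1}{m^2}.
\]
By a union bound, all inner entries are within $p/2$ of zero except with
probability $2N^s\exp(-p^2m^2/(8(s+1)))$. So hybrid $s$ is within this total
variation distance of $(\mathbf u,H^*_S)$. This proves the claim for $\pla_S$.

For $Y\sim\nul$, run the same argument with an arbitrary $S$, with $\xi^{(0)}=0$,
and with no entry declared inner. Only case (a) occurs, and the last hybrid is
exactly $(\mathbf u,H^*)$. \qed

\subsection{Proof of the Auxiliary Lemma}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:fiber}]
Let $(u_i,b_i)_i$ be a challenge, in which either $b_i=P(u_i)+e_i$ or the $b_i$
are uniform. Sample $f'$ independently from the law of $f$.

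For (a), output $f'(u_i)+b_i+N(0,\tau^2-\eta^2)$ at each point. Since $f'+P$ is
uniform, the two kinds of challenge give the two distributions in (a).

For (b), define hybrids $j=0,\dots,m-r$. In hybrid $j$, the value at $u_i$ is
$f(u_i)+g_i$ if $z_1(u_i)=\dots=z_j(u_i)=0$, and is fresh and uniform otherwise.
Hybrid $0$ is the first distribution in (b). Hybrid $m-r$ is the second, because
$f$ vanishes on $W_S$.

To compare hybrids $j-1$ and $j$, output
\[
f'(u_i)+z_j(u_i)\,b_i+N\big(0,\;\tau^2-z_j(u_i)^2\eta^2\big)
\]
at the points where $z_1=\dots=z_{j-1}=0$, and fresh uniform values at the other
points. The variance is nonnegative by \eqref{eq:box}.

Suppose that $b_i=P(u_i)+e_i$. The polynomial $z_jP$ has degree at most $d+1=D$,
and each of its $\psi$-monomials contains $z_j$. It therefore lies in the subgroup
on which $f'$ is uniform, so $f'+z_jP$ has the law of $f$. The total noise at each
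of these points is an independent $N(0,\tau^2)$. We obtain hybrid $j-1$.

Suppose instead that the $b_i$ are uniform. A nonzero integer multiple of a uniform
element of $\T$ is uniform, so the points with $z_j(u_i)\ne0$ receive independent
uniform values. The points with $z_1=\dots=z_j=0$ receive
$f'(u_i)+N(0,\tau^2)$. We obtain hybrid $j$. Summing over $j$ proves (b).
\end{proof}

\section{Unconditional Bounds for the Two Problems}\label{sec:evidence}

The results of this section are not needed for the main theorems.

\subsection{Bounded Independence of the Evaluations}

\begin{proposition}\label{prop:indep}
Fix $0<\gamma<1$ and an integer $d\ge8/\gamma$, and let $m$ be large. Let
$\Omega\subset\Z^m$ be a $B$-box with $B\ge m$, and let
$n\le|\Omega|^{1-\gamma}$. With probability at least $1-|\Omega|^{-\gamma d/2}$
over the list $u_1,\dots,u_n$, any $\lfloor m/2\rfloor$ of the values $P(u_i)$ are
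independent and uniform.
\end{proposition}

\begin{proof}
Call a set of $h$ points of the list \emph{bad} if $d+2\le h\le m/2$ and the set
lies in the affine hull of $\lfloor\gamma h/4\rfloor$ of its members. Such a hull
contains at most $(mB)^{\gamma h/4}\le B^{\gamma m/4}\le|\Omega|^{\gamma/4}$ points
of $\Omega$. So the expected number of bad sets of size $h$ is at most
\[
n^h\,2^h\,\big(2|\Omega|^{-(1-\gamma/4)}\big)^{(1-\gamma/4)h}
\le\big(4|\Omega|^{-\gamma/2}\big)^h .
\]
The sum over $h\ge d+2$ is at most $|\Omega|^{-\gamma d/2}$ for large $m$. Assume
from now on that there is no bad set.

Let $V$ consist of at most $m/2$ points of the list, and let $u\in V$. Consider a
nonempty set $Z$ of vectors $v-u$ with $v\in V\setminus\{u\}$. If $|Z|\le d$, then
$\mathrm{rank}(Z)\ge1\ge|Z|/d$. Otherwise $u$ and the corresponding points $v$ form
a set of size at least $d+2$ that is not bad, and so
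\[
\mathrm{rank}(Z)\ge\gamma|Z|/4-1\ge|Z|/d .
\]
By Lemma~\ref{lem:cover}, the vectors $v-u$ split into $d$ linearly independent
sets. Choose a linear form $L_j$ that equals $1$ on the $j$th set. The polynomial
$\prod_{j\le d}(1-L_j(x-u))$ equals $1$ at $u$ and vanishes on the rest of $V$.

Since $u$ was arbitrary, the matrix of monomials of degree at most $d$ at the
points of $V$ has rank $|V|$. Evaluation is therefore a surjective homomorphism onto
$\T^V$, and it maps the uniform distribution to the uniform distribution.
\end{proof}

\subsection{Local Tests below Half the Dimension}

An integer array $T$ indexed by $[R]^s$ defines a character
$\chi_T(Y)=e^{2\pi i\langle T,Y\rangle}$. Identify $\phi(u)$ with the symmetric
tensor $(1,u)^{\otimes D}$. Then $T$ becomes a tensor of order $sD$ on $\Q^{m+1}$
with the same set of entries. Let $V(T)$ be the least subspace with
$T\in V(T)^{\otimes sD}$. It is spanned by the fibers of this tensor.

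Let $\mathcal F_j$ be the closed span in $L^2(\nul)$ of the characters with
$\dim V(T)\le j$. This space contains every square-integrable function of the values
of $Y$ on an affine subspace of dimension less than $j$, and all linear combinations
of such functions. It plays the role that low-degree polynomials play for Planted
Clique.

\begin{proposition}\label{prop:local}
In the setting of Hypothesis~\ref{hyp:hs}, let $j=\lfloor m^{1/(sD)}\rfloor+1$.
Every $f\in\mathcal F_j$ satisfies
\[
|\E_\pla f-\E_\nul f|\le2^{-\Omega(m)}\,\|f\|_{L^2(\nul)} .
\]
\end{proposition}

\begin{proof}
The characters are orthonormal under $\nul$. By Cauchy--Schwarz, it suffices to
bound $\Sigma=\sum|\E_\pla\chi_T|^2$, where $T$ ranges over nonzero arrays with
$\dim V(T)\le j$.

Let $\widehat W_S=\{(y,Sy):y\in\Q^{r+1}\}$. The character $\chi_T$ is trivial on the
noiseless support of $\pla_S$ exactly when $M^{\otimes s}T$ is supported on $I^s$.
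This is equivalent to $V(T)\subseteq\widehat W_S$. Hence, for independent $S$ and
$S'$,
\[
\Sigma=\E_{S,S'}\sum_{\substack{T\ne0,\ \dim V(T)\le j\\
V(T)\subseteq\widehat W_S\cap\widehat W_{S'}}}e^{-4\pi^2\eta^2\|T\|_2^2}.
\]

The dimension of $\widehat W_S\cap\widehat W_{S'}$ is the nullity of $S-S'$. Each
column of $S-S'$ has $m-r$ independent entries, and each entry takes any given value
with probability at most $1/2$. The earlier columns span a space of dimension at
most $r$. So a column lies in that span with conditional probability at most
$2^{-(m-2r)}$. The nullity is thus at least $h$ with probability at most
$(m2^{-(1-2\beta)m})^h$.

Suppose that the intersection has dimension $h\ge1$. We count the arrays $T$ in the
sum whose largest entry has absolute value $L$. Choose $i=\dim V(T)\le\min(h,j)$.
Then choose $i$ fibers that span $V(T)$. Each lies in the intersection, so it is
determined by $h$ fixed coordinates. Given $V(T)$, the array $T$ is determined by
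$i^{sD}$ entries. The count is therefore at most $j(3L)^q$, where $q=2hj^{sD-1}$.
Since $q$ and $1/\eta$ are at most $\poly(m)$,
\[
\sum_{L\ge1}j(3L)^qe^{-4\pi^2\eta^2L^2}
\le\frac{j}{\eta}\Big(\frac{3\sqrt q}{\eta}\Big)^q
=m^{O(q)}=2^{o(m)\cdot h}.
\]
Thus $\Sigma\le\sum_{h\ge1}2^{-(1-2\beta-o(1))mh}=2^{-\Omega(m)}$.
\end{proof}

\subsection{An Algorithm above Half the Dimension}

\begin{proposition}\label{prop:easy}
Let $s=2$, $D\ge2$ and $1/2<\beta<1$. Let $r=\lfloor\beta m\rfloor$ and
$\eta=m^{-c}$, where $c$ is a sufficiently large constant. Then $\pla$ and $\nul$
can be distinguished with advantage $1-o(1)$ in time $m^{O(m)}$.
\end{proposition}

\begin{proof}
Take $B=m^\kappa$ for an integer $\kappa>2/(2\beta-1)$, and let
$\Omega=\Omega(r,B)$. Then $B^{2r}/|\Omega|\to\infty$. Compute
$Z=\sum_{u,v\in\Omega}e^{2\pi iY(u,v)}$. Under $\nul$ the terms are distinct
characters, so $\E|Z|^2=|\Omega|^2$.

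Under $\pla_S$, condition on the noise. Consider the terms with
$(u,v)\notin W_S\times W_S$. If $z_j(u)\ne0$, the coordinates of
$\psi(u)\otimes\psi(v)$ outside $I^2$ include $z_j(u)$ and its products with all
adapted coordinates of $u$ and $v$. These determine $(u,v)$. The same is true if
$z_j(v)\ne0$. So these terms are distinct characters up to fixed phases, and their
sum has second moment at most $|\Omega|^2$.

The other $B^{2r}$ terms depend only on the noise. For large $c$, each of their
values $Y(u,v)$ is Gaussian with variance at most $m^{-2}$. With probability
$1-o(1)$, all these terms have real part at least $1/2$. By Markov's inequality, the
test $|Z|\ge B^{2r}/4$ succeeds.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:main}

\subsection{Detection}

\begin{proof}[Proof of Theorem~\ref{thm:variants}]
For part 1 we use the symmetric mode with $n_\ell=n$ and $k_\ell=k$, and we keep
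only the tuples with $i_1<\dots<i_s$. For part 2 we use the partite mode. Let
$\mathcal A$ be a test of polynomial size.

\paragraph{Parameters.}
Put $\varepsilon=\alpha/8$ and $n_{\min}=\min_\ell n_\ell$. Let $m$ be the largest
integer with $m^{m/\varepsilon}\le n_{\min}$. The sizes are polynomially related, so
$n_\ell=m^{\Theta(m)}$ for all $\ell$. Set
\[
r=\lfloor(1/2-\varepsilon)m\rfloor,\qquad
B_\ell=\Big\lceil n_\ell^{1/((1-\varepsilon)m)}\Big\rceil .
\]
Then $m^{1/\varepsilon}\le B_\ell\le m^{O(1)}$ and
$n_\ell\le|\Omega_\ell|^{1-\varepsilon}$. Let $\rho_\ell$ be the density of $W_S$ in
$\Omega_\ell$. By \eqref{eq:box} it does not depend on $S$, and for large $m$,
\begin{equation}\label{eq:rho}
\log\frac1{\rho_\ell}=(m-r)\log(mB_\ell)
\le(1+o(1))\frac{(1/2+\varepsilon)(1+\varepsilon)}{1-\varepsilon}\log n_\ell
\le\Big(\frac12+\alpha\Big)\log n_\ell .
\end{equation}

Choose a constant $C$ with $n_{\min}^C\ge(\max_\ell n_\ell)^s$. Let $d$ be the degree
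that Hypothesis~\ref{hyp:np} gives for $\gamma=\varepsilon$ and this $C$, and let
$D=d+1$. Both $R$ and $F$ are $\poly(m)$, so $N=\max_\ell n_\ell$ for large $m$.

Finally choose the constant $c$ so large that $\eta=m^{-c}\le\tau/F$, that every
$B_\ell\le m^c$, and that all the circuits below have size at most $m^{cm}$,
including the overhead $t_0$. Theorem~\ref{thm:general} then applies with
$\delta=N^{-s}$. Since $N=2^{O(m\log m)}$, it gives
\[
\delta'\le sm/N+2N^se^{-\Omega(m^2)}=o(1).
\]

\paragraph{Adjusting the clique size.}
By \eqref{eq:rho}, the number $\theta_\ell=k_\ell/(n_\ell\rho_\ell)$ is at most $1$.
After the reduction, \emph{retain} each vertex of part $\ell$ independently with
probability $\theta_\ell$. In the symmetric mode there is one coin per vertex. Then
resample, with density $p$, every potential edge that contains a vertex which is not
retained.

This step maps $H^*$ to the null model. Now consider $H^*_S$. By
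Lemma~\ref{lem:urn}, the indicators $\mathbf 1[u^\ell_i\in W_S]$ for one list are
within total variation distance $4n_\ell/|\Omega_\ell|=o(1)$ of independent
Bernoulli$(\rho_\ell)$ variables. Up to this error, each vertex is independently
both retained and labeled in $W_S$ with probability $k_\ell/n_\ell$. All edges on
such vertices are present, and the other edges are independent with density $p$. So
$H^*_S$ is mapped to within $o(1)$ of the planted model, uniformly in $S$.

\paragraph{Conclusion.}
Let $\mathcal B$ take $Y$ as input, run the reduction and the resampling step, and
apply $\mathcal A$. By Theorem~\ref{thm:general}, its acceptance probability under
$\nul$ is within $o(1)$ of that of $\mathcal A$ under the null model. For every $S$,
its acceptance probability under $\pla_S$ is within the same $o(1)$ bound of that of
$\mathcal A$ under the planted model. Hypothesis~\ref{hyp:hs} with
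$\beta=1/2-\varepsilon$ says that $\mathcal B$ has advantage $o(1)$. Hence so does
$\mathcal A$.
\end{proof}

\subsection{Recovery and the Optimal Advantage}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part 1 is the case $s=2$, $p=1/2$ of Theorem~\ref{thm:variants}.

For part 2, suppose that a polynomial-size circuit $\mathcal A$ recovers the planted
set with probability at least a constant $\lambda>0$ for infinitely many $n$. Use
the parameters above, and run the reduction and the resampling step on
$Y\sim\pla_S$. Let $K$ be the set of retained vertices with labels in $W_S$. A
circuit that knows $S$ can take $(\mathbf u,H)$, perform the resampling, and check
whether $\mathcal A$ outputs $K$. By Theorem~\ref{thm:general}, $\mathcal A$
therefore outputs $K$ with probability at least $\lambda-o(1)$.

With probability $1-o(1)$ we have $|K|\ge r+1$. Given $K$, its labels are a uniform
sample without replacement from the $B^r$ points of $W_S\cap\Omega$. A proper affine
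subspace of $W_S$ contains at most $B^{r-1}$ of these points. So the first $r+1$
labels are affinely independent except with probability $O(r/B)=o(1)$. In that case
they determine $S$ by linear algebra. We have found $S$ with probability at least
$\lambda-o(1)$ using a circuit of size $m^{O(m)}$, for infinitely many $m$. This
contradicts the search form of Hypothesis~\ref{hyp:hs}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
Nagda and Raghavendra \cite{NR25} prove the following under the Planted Clique
Hypothesis. For $k=n^{1/2-\alpha}$, the expectations of any $\{\pm1\}$-valued
randomized polynomial-time test under the two models differ by at most
$(1+o(1))k^2/(\sqrt\pi\,n)$. They also observe that thresholding the number of edges
attains this value. Their quantity is twice our advantage, and
Theorem~\ref{thm:main} supplies their hypothesis.
\end{proof}

\end{document}
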